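\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{ScaleHypothesis}{Single Scale Hypothesis}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Scalar curvature rigidity of the sphere at a single scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that Llarull's rigidity theorem remains true when distances are compared at only one scale, provided that this scale is below a dimensional constant. No bound on the differential of the map is needed. The proof combines an oriented spinor inequality with an estimate of Korn type whose constants do not depend on the Riemannian metric.
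\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed, connected, oriented Riemannian manifold of dimension $n \geq 3$, and let $R$ be its scalar curvature. We write $S^n$ for the unit sphere in $\mathbb{R}^{n+1}$, and $d$ for the Riemannian distance on either manifold. Let $f: M \to S^n$ be a continuous map, and let $\theta>0$. We consider the following condition:

\begin{ScaleHypothesis}
If $x,y \in M$ satisfy $d(x,y) \leq \theta$, then $d(f(x),f(y)) \leq \theta$.
\end{ScaleHypothesis}

\begin{theorem}
\label{main.theorem}
For each $n \geq 3$ there is a constant $\theta_n>0$, depending only on $n$, with the following property. Suppose that $M$ is spin, that $R \geq n(n-1)$, and that $f: M \to S^n$ is a continuous map of non-zero degree. If the Single Scale Hypothesis holds for some $\theta \in (0,\theta_n]$, then $f$ is an isometry.
\end{theorem}

Let $\omega_f(\theta) = \sup \{d(f(x),f(y)): d(x,y) \leq \theta\}$ be the modulus of continuity of $f$. The theorem says that, unless $f$ is an isometry, $\omega_f(\theta) > \theta$ for \emph{every} $\theta \in (0,\theta_n]$. Llarull's theorem \cite{Llarull} gives this inequality for \emph{some} $\theta$, which depends on $g$ and $f$. The Single Scale Hypothesis does not bound the Lipschitz constant or the area dilation of $f$. Moreover, $\theta$ may be far larger than the injectivity radius of $g$, so $f$ cannot be mollified in local coordinates.

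A basic question in Gromov's program \cite{Gromov} is how much metric information is needed for a sharp scalar curvature comparison. For convex Euclidean polytopes, one needs no comparison of distances at all. We refer to Wang, Xie, and Yu \cite{Wang-Xie-Yu}, Brendle \cite{Brendle}, and Bi \cite{Bi}, and to Wang and Xie \cite{Wang-Xie} for the non-spin case. In positive curvature, an additional assumption is needed even for the hemisphere with its boundary data fixed, by the examples of Brendle, Marques, and Neves \cite{Brendle-Marques-Neves}.

The sharp results closest to ours all assume a pointwise bound on $df$. Llarull's theorem was generalized by Goette and Semmelmann \cite{Goette-Semmelmann} and by Listing \cite{Listing}. It was extended to Lipschitz maps in \cite{Baer}, \cite{Cecchini-Hanke-Schick}, \cite{Lee-Tam}, and its stability was studied in \cite{Hirsch-Zhang}. Wang, Wang, Xie, and Zhu \cite{Wang-Wang-Xie-Zhu} removed the spin assumption for $1$-Lipschitz maps. Theorem \ref{main.theorem} dispenses with the pointwise bound, and keeps both the sharp constant and the rigidity statement.

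The result has limitations. Our constant $\theta_n$ is small, and we do not know its optimal value. We need $M$ to be spin, although this is used only in Section \ref{spinors}. We also do not resolve the main problem left open in \cite{Wang-Wang-Xie-Zhu}, which concerns area-nonincreasing maps on non-spin manifolds.

Let us describe the argument. We slice $S^n$ by concentric spheres at spacing $\theta$. Their preimages are essentially level sets of a $1$-Lipschitz function on $M$. Averaging these functions over all slicings, we obtain a Lipschitz map $v: M \to S^n$ which is close to $f$. The idea of averaging $1$-Lipschitz functions to control a trace is taken from Burago and Ivanov \cite{Burago-Ivanov}. As in \cite{Brendle}, we measure the differential of the approximating map by a trace norm, and we are left with an error term that has no sign. In our case, the error is a function $\zeta$ of size $O(\theta)$. We show that it can be absorbed into the good terms of the spinor inequality (see Proposition \ref{main.estimate}). The main obstacle is that a single slicing cannot detect a $\theta$-periodic displacement of $f$ across its spheres. We rule this out by integrating a Jacobian determinant built from two transversal slicings. This step is in the spirit of Korn's inequality, and of the theorem of Beckman and Quarles \cite{Beckman-Quarles} on maps which preserve one distance.

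\section{An oriented version of Llarull's inequality}

\label{spinors}

\begin{definition}
Let $L$ be a linear map between oriented Euclidean vector spaces of the same dimension $m \geq 2$. We put $\sigma(L) = \max_Q \langle L,Q \rangle$, where $Q$ ranges over the orientation-preserving linear isometries and $\langle L,Q \rangle = \tr(Q^{-1} L)$. The maximum over all linear isometries is the trace norm $\|L\|_\tr$.
\end{definition}

Averaging over $Q$ shows that $\sigma(L) \geq 0$. We can find positively oriented orthonormal bases such that $L e_i = \lambda_i \bar{e}_i$, where the real numbers $\lambda_i$ may be negative. By Horn's description of the diagonal of a rotation matrix \cite{Horn},
\begin{equation}
\label{horn}
\sigma(L) = \max \Big \{ \sum_{i=1}^m \varepsilon_i \lambda_i: \varepsilon_i = \pm 1, \ \prod_{i=1}^m \varepsilon_i = 1 \Big \}.
\end{equation}

The next result follows from the arguments in \cite{Llarull}, \cite{Goette-Semmelmann}, and \cite{Listing} if one keeps track of the grading. We write $\Lambda_m = \frac{4(m-1)}{m-2}$.

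\begin{proposition}
\label{oriented.llarull}
Let $X$ be a closed, connected Riemannian spin manifold of even dimension $m \geq 4$, and let $F: X \to S^m$ be a Lipschitz map of positive degree. Then the lowest eigenvalue of
\[\mathcal{L}_F = -\Lambda_m \Delta + R_X - \frac{m-1}{m} \, \sigma(dF)^2\]
is nonpositive.
\end{proposition}

\textbf{Proof.}
Suppose that it is positive. We approximate $F$ uniformly by smooth maps whose differentials are uniformly bounded and converge almost everywhere. The lowest eigenvalues converge, so we may assume that $F$ is smooth. Choose a smooth function $U \geq \frac{m-1}{m} \sigma(dF)^2$ such that $-\Lambda_m \Delta + R_X - U$ is still positive, and let $u>0$ be its first eigenfunction. After multiplying the metric by $u^{\frac{4}{m-2}}$, we have $R_X > \frac{m-1}{m} \sigma(dF)^2$ everywhere.

Let $\mathcal{S}$ and $\mathcal{S}_0$ be the spinor bundles of $X$ and $S^m$, and let $\mathcal{D}$ be the twisted Dirac operator on $\mathrm{Hom}(F^* \mathcal{S}_0,\mathcal{S})$. We call a homomorphism even if it preserves chirality. By the Atiyah-Singer theorem, the index of $\mathcal{D}$ on even sections is $\chi(S^m) \deg F = 2 \deg F > 0$. Hence there is a non-trivial even harmonic section.

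We have $\mathcal{D}^2 = \nabla^* \nabla + \frac{1}{4} R_X + \mathcal{R}$. At a given point, choose positively oriented orthonormal bases with $dF(e_i) = \lambda_i \bar{e}_i$. They identify $\mathrm{Hom}(F^* \mathcal{S}_0,\mathcal{S})$ with the complex Clifford algebra, and the even homomorphisms with its even part. Under this identification,
\[\mathcal{R} \phi = \frac{1}{2} \sum_{i<j} \lambda_i \lambda_j \, e_i e_j \, \phi \, e_i e_j.\]
Given $I \subset \{1,\hdots,m\}$, put $\varepsilon_i = -1$ for $i \in I$ and $\varepsilon_i = 1$ otherwise. The monomial $e_I$ is an eigenvector of $-4\mathcal{R}$ with eigenvalue
\[\sum_{i \neq j} \varepsilon_i \varepsilon_j \lambda_i \lambda_j \leq \frac{m-1}{m} \, \Big ( \sum_i \varepsilon_i \lambda_i \Big )^2.\]
If $|I|$ is even, then $\prod \varepsilon_i = \prod (-\varepsilon_i) = 1$, and therefore $|\sum \varepsilon_i \lambda_i| \leq \sigma(dF)$. Thus $\frac{1}{4} R_X + \mathcal{R}$ is positive definite on even homomorphisms. This contradiction proves Proposition \ref{oriented.llarull}. \\

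\begin{corollary}
\label{test.function}
Suppose that $M$ is spin and $R \geq n(n-1)$. Let $v: M \to S^n$ be a Lipschitz map of positive degree, and let $Z \in L^\infty(M)$. Assume that $\|dv\|_\tr \leq n+1$, $Z \leq 1$, and $\sigma(dv) \leq n-Z$ almost everywhere. Let $m$ be the even number in $\{n,n+1\}$. Then there is a non-zero function $w \in H^1(M)$ such that
\[\int_M \Big ( \frac{4}{m-2} \, |\nabla w|^2 + \Big ( 2Z - \frac{Z^2}{m} \Big ) \, w^2 \Big ) \leq 0.\]
\end{corollary}

\textbf{Proof.}
Put $W = m(m-1) - \frac{m-1}{m} (m-Z)^2$, and let $\nu \leq m(m-1)$ be the lowest eigenvalue of $-\Lambda_m \Delta + W$ on $M$. The assertion is that $\nu \leq 0$. If $n$ is even, this follows at once from Proposition \ref{oriented.llarull}.

Suppose that $n$ is odd and $\nu>0$. On the Riemannian product $\mathbb{R} \times M$, we define $F(s,x) = (\tanh s, \frac{v(x)}{\cosh s}) \in S^m$ and $\kappa = (\cosh s)^{-2}$. With the appropriate orientation, (\ref{horn}) gives
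\[\cosh s \cdot \sigma(dF) \leq \max \{1+\sigma(dv), \, \|dv\|_\tr - 1\} \leq m-Z.\]
Let $\mathcal{A} = -\Lambda_m \partial_s^2 + n(n-1)$. The positive function $(\cosh s)^{-\frac{n-1}{2}}$ is annihilated by $\mathcal{A} - m(m-1) \kappa$, so $\mathcal{A} \geq m(m-1) \kappa$ as quadratic forms. On each slice $\{s\} \times M$, we have $-\Lambda_m \Delta + \kappa W \geq \kappa \nu$, since $0 \leq \kappa \leq 1$. Consequently,
\[\mathcal{L}_F \geq \mathcal{A} - (m(m-1) - \nu) \, \kappa \geq \frac{\nu}{m(m-1)} \, \mathcal{A} \geq \frac{n-1}{n+1} \, \nu.\]

For $T$ large, we define a map $F_T$ on $(\mathbb{R}/8T\mathbb{Z}) \times M$ as follows. It agrees with $F$ for $|s| \leq 2T$. It contracts to the two poles along meridians for $2T \leq |s| \leq 3T$. On the remaining part, it depends only on $s$ and traverses one meridian at constant speed. Then $\deg F_T = \deg v$, and $|dF_T| = O(T^{-1})$ outside $[-T,T] \times M$. Choose functions of $s$ with $\phi_1^2+\phi_2^2 = 1$ and $\phi_i' = O(T^{-1})$, such that $\phi_1$ is supported in $(-2T,2T)$ and $\phi_2$ vanishes on $[-T,T]$. Localizing with these functions, we see that $\mathcal{L}_{F_T}$ is positive for large $T$. This contradicts Proposition \ref{oriented.llarull}, and Corollary \ref{test.function} follows. \\

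\section{Approximating $f$ by a Lipschitz map}

\label{approximation}

In this section and the next, we assume that $f$ satisfies the Single Scale Hypothesis and that $\theta$ is sufficiently small depending on $n$. We make no assumption on the curvature of $M$. The constants $C$, and those implicit in $O(\cdot)$, depend only on $n$.

For $a \in S^n$, let $d_a = d(a,\cdot)$. For $c \in [0,\theta)$, we refer to the components of $\mathbb{R} \setminus (c+\theta \mathbb{Z})$ as $c$-cells. We abbreviate $\alpha = (a,c)$.

\begin{lemma}
\label{functions}
There are $1$-Lipschitz functions $t_\alpha: M \to \mathbb{R}$, jointly Borel measurable in $(\alpha,x)$, such that $|t_\alpha - d_a \circ f| \leq \theta$. Moreover, whenever $d_a(f(x))$ lies in a $c$-cell, $t_\alpha(x)$ lies in the same $c$-cell.
\end{lemma}

\textbf{Proof.}
Let $K(x)$ be the least element of $c+\theta \mathbb{Z}$ which is at least $d_a(f(x))$. By hypothesis, $|K(x)-K(y)| \leq \theta$ if $d(x,y) \leq \theta$. Subdividing a minimizing geodesic, we obtain $|K(x)-K(y)| \leq d(x,y) + \theta$ for all $x,y$. Hence the $1$-Lipschitz functions
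\[t'(x) = \inf_{y \in M} (K(y) + d(x,y)), \qquad t''(x) = \sup_{y \in M} (K(y) - \theta - d(x,y))\]
both lie between $K-\theta$ and $K$. They are lower semicontinuous in $(\alpha,x)$, because $K$ is lower semicontinuous and $M$ is compact. We define $t_\alpha = \frac{1}{2} (t'+t'')$.

If $d_a(f(x))$ lies in a $c$-cell, then $K$ is constant on a closed ball around $x$ of some radius $\varepsilon \in (0,\theta)$. It follows that $|K(x)-K(y)| \leq d(x,y)+\theta-\varepsilon$ for all $y$. Thus $t'(x) > K(x)-\theta$ and $t''(x) < K(x)$, which gives $K(x)-\theta < t_\alpha(x) < K(x)$. This proves Lemma \ref{functions}. \\

For fixed $x$ and $a$, the last statement of Lemma \ref{functions} applies to all but one value of $c$. This justifies the chain rule, almost everywhere, when we compose $t_\alpha$ with Lipschitz functions that are smooth on each $c$-cell. Pointwise statements involving derivatives are understood almost everywhere.

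A bar will denote the average over $c \in [0,\theta)$. Let $\mu_c(s)$ be the midpoint of the $c$-cell containing $s$, so that $\overline{\mu_c(s)} = s$. Let $I_c$ be the closure of the union of all $c$-cells with midpoint in $[\frac{\pi}{4},\frac{3\pi}{4}]$. We put
\[\tau_c(s) = \int_0^s 1_{I_c}, \qquad \omega(s) = \overline{1_{I_c}(s)}.\]
Let $da$ be the multiple of the volume measure of $S^n$ for which
\[\int \omega(d_a(y)) \sin d_a(y) \, da = n\]
for all $y \in S^n$, and let $d\alpha = \theta^{-1} \, da \, dc$. Integration by parts gives $-\int_0^\pi \overline{\tau_c} \cos s \sin^{n-1} s \, ds = \frac{1}{n} \int_0^\pi \omega \sin^n s \, ds$. By rotational symmetry, this implies
\begin{equation}
\label{reproducing}
-\int a \, \tau_c(d_a(y)) \, d\alpha = y
\end{equation}
for all $y \in S^n$.

\begin{definition}
We define $V: M \to \mathbb{R}^{n+1}$, $v: M \to S^n$, and $\zeta: M \to \mathbb{R}$ by
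\[V = -\int a \, \tau_c(t_\alpha) \, d\alpha, \qquad v = \frac{V}{|V|}, \qquad \zeta = |V|-1.\]
\end{definition}

By (\ref{reproducing}), $|V-f| \leq C\theta$. Hence $v$ is well-defined and homotopic to $f$, and $|dv| \leq C$. We use the notation
\begin{align*}
r_a &= d_a \circ v, & e_a &= (\nabla d_a) \circ v, & \xi &= \exp_v^{-1}(f), & \xi_a &= d_a \circ f - r_a, \\
\delta_\alpha &= t_\alpha - r_a, & \gamma_\alpha &= \tau_c(t_\alpha) - \tau_c(r_a), & \chi_\alpha &= 1_{I_c}(t_\alpha), & J &= \det dv.
\end{align*}
The quantities $\zeta$, $\xi$, $\delta_\alpha$, and $\gamma_\alpha$ are all $O(\theta)$, and $|\xi_a| \leq |\xi|$. Both $\chi_\alpha$ and $\gamma_\alpha$ vanish unless $r_a$ is within $C\theta$ of $[\frac{\pi}{4},\frac{3\pi}{4}]$. In that range, $\sin r_a \geq \frac{1}{2}$ and
\begin{equation}
\label{taylor}
\xi_a = \langle \xi,e_a \rangle + O(|\xi|^2).
\end{equation}

At almost every $x \in M$, choose an orientation-preserving isometry $Q: T_x M \to T_{v(x)} S^n$ with $\sigma(dv) = \langle dv,Q \rangle$. We define
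\[D = \int \chi_\alpha \sin r_a \, \big ( 1 - dt_\alpha(Q^{-1} e_a) \big ) \, d\alpha, \qquad E = D + |\xi|^2 + \int \chi_\alpha \, \delta_\alpha^2 \, d\alpha.\]
Since $|dt_\alpha| \leq 1$, we have $0 \leq D \leq E \leq C$. Formula (\ref{sigma.exact}) below shows that $D$ is measurable and independent of the choice of $Q$.

\begin{lemma}
\label{symmetry}
Let $b$ be a measurable function supported in $[\frac{\pi}{5},\frac{4\pi}{5}]$ with $|b| \leq 1$, and let $h$ be one of the functions $\sin$ and $\sin^{1-n}$. Let $b_* = \int b(d_a(y)) \, h(d_a(y)) \, da$, which is independent of $y \in S^n$. Then
\begin{align*}
\int b(d_a \circ f) \, h(r_a) \, da &= b_* + O(|\xi|^2), \\
\int b(d_a \circ f) \, h(r_a) \, e_a \otimes e_a \, da &= \frac{b_*}{n} \, \id + O(|\xi|).
\end{align*}
\end{lemma}

\textbf{Proof.}
Fix $y = f(x)$, and regard the two integrals as functions of the point $z = v(x)$. They are bounded in $C^2$ on the ball of radius $\frac{\pi}{10}$ around $y$, and they are equivariant under the stabilizer of $y$ in $O(n+1)$. Hence, at $z=y$, the first integral has value $b_*$ and vanishing gradient, and the second is a multiple of the identity with trace $b_*$. Lemma \ref{symmetry} now follows from Taylor's theorem. \\

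\begin{proposition}
\label{pointwise}
We have
\begin{align}
\label{moments}
&\zeta = -\int \gamma_\alpha \cos r_a \, d\alpha, \qquad \int \gamma_\alpha \sin r_a \, e_a \, d\alpha = 0, \\
\label{gamma.bound}
&\zeta^2 + \int \gamma_\alpha^2 \, d\alpha \leq CE, \\
\label{derivative.bound}
&|dv-Q|^2 + (J-1)^2 + \int \chi_\alpha \, |d\delta_\alpha|^2 \, d\alpha \leq C \, (D+|\xi|^2+\zeta^2) \leq CE, \\
\label{sigma.expansion}
&\sigma(dv) = n - D - n\zeta + O(\theta D + |\xi|^2 + \zeta^2).
\end{align}
Moreover, $\|dv\|_\tr \leq n+C\theta$.
\end{proposition}

\textbf{Proof.}
By (\ref{reproducing}), $\zeta v = V-v = -\int a \, \gamma_\alpha \, d\alpha$. Since $a = \cos r_a \, v - \sin r_a \, e_a$, this gives (\ref{moments}). If $\chi_\alpha = 0$, then $\tau_c(t_\alpha) = \tau_c(d_a \circ f)$ by Lemma \ref{functions}. Therefore $|\gamma_\alpha| \leq \chi_\alpha |\delta_\alpha| + |\xi|$ for almost every $\alpha$, and (\ref{gamma.bound}) follows.

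Differentiating $V$ and projecting to $T_v S^n$, we obtain
\begin{equation}
\label{dv}
(1+\zeta) \, dv = \int \chi_\alpha \sin r_a \, e_a \otimes dt_\alpha \, d\alpha.
\end{equation}
In particular,
\begin{equation}
\label{sigma.exact}
(1+\zeta) \, \sigma(dv) = \int \chi_\alpha \sin r_a \, d\alpha - D.
\end{equation}
Lemma \ref{functions} gives $\overline{\chi_\alpha} = \omega(d_a \circ f)$. Hence, by Lemma \ref{symmetry},
\[\int \chi_\alpha \sin r_a \, d\alpha = n+O(|\xi|^2), \qquad \int \chi_\alpha \sin r_a \, e_a \otimes e_a \, d\alpha = \id + O(|\xi|).\]
The first of these identities yields (\ref{sigma.expansion}). Together with (\ref{dv}) and the triangle inequality, it also yields the bound for $\|dv\|_\tr$.

Finally, $|\nabla t_\alpha - Q^{-1} e_a|^2 \leq 2 \, (1-dt_\alpha(Q^{-1} e_a))$, so
\[\int \chi_\alpha \, |\nabla t_\alpha - Q^{-1} e_a|^2 \, d\alpha \leq CD.\]
Substituting this and the second identity into (\ref{dv}) gives the bound for $|dv-Q|$. The remaining terms in (\ref{derivative.bound}) are estimated using $\det Q = 1$ and $\nabla \delta_\alpha = \nabla t_\alpha - (dv)^T e_a$. This proves Proposition \ref{pointwise}. \\

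\section{An estimate of Korn type}

\label{korn}

We keep the assumptions of Section \ref{approximation}. Our aim is to control the error terms in (\ref{sigma.expansion}) by the good term $D$.

\begin{definition}
A function $G \in L^\infty(M)$ constructed from our data is called negligible if there are constants $C,q>0$, depending only on $n$, such that
\[\Big | \int_M G \, w^2 \Big | \leq C \theta^q \int_M (E \, w^2 + |\nabla w|^2)\]
for all $w \in H^1(M)$. We write $G_1 \approx G_2$ if $G_1-G_2$ is negligible.
\end{definition}

By the Cauchy-Schwarz inequality, $G$ is negligible in each of the following cases:
\begin{itemize}
\item $|G| \leq C\theta^q E$ for some $q>0$.
\item $|G| \leq C \, (G_0 + \sqrt{G_0 E})$, where $G_0 \geq 0$ is negligible.
\item $G = \dv Y$ in the weak sense, where $|Y| \leq C\theta \sqrt{E}$.
\end{itemize}

Given a vector field $X$ on $S^n$, we put $\hat{X} = \mathrm{adj}(dv) \, (X \circ v)$, where $\mathrm{adj}$ denotes the adjugate. Similarly, we put $\hat{e}_a = \mathrm{adj}(dv) \, e_a$. Then
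\begin{equation}
\label{adjugate}
dr_a(\hat{e}_a) = J, \qquad |\hat{e}_a - Q^{-1} e_a| \leq C\sqrt{E}.
\end{equation}
Pullback by a Lipschitz map commutes with the exterior derivative. Hence, for every smooth $X$ and every Lipschitz function $P$ on $M$, the Piola identity
\begin{equation}
\label{piola}
\dv(P \hat{X}) = dP(\hat{X}) + P \, J \, (\dv X) \circ v
\end{equation}
holds in the weak sense. The vector field $(\sin d_a)^{1-n} \, \nabla d_a$ is divergence-free away from $\pm a$. Therefore, if $P$ vanishes wherever $r_a \notin [\frac{\pi}{5},\frac{4\pi}{5}]$, then
\begin{equation}
\label{piola.radial}
\dv \big ( (\sin r_a)^{1-n} \, P \, \hat{e}_a \big ) = (\sin r_a)^{1-n} \, dP(\hat{e}_a).
\end{equation}

In what follows, $\bar{\delta}_a = \overline{\delta_\alpha}$ and $E_a = |\xi|^2 + \overline{\delta_\alpha^2} + \overline{|d\delta_\alpha|^2}$. The next lemma relates the function $\xi_a$, which is merely continuous, to the Lipschitz functions $\delta_\alpha$.

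\begin{lemma}
\label{correctors}
For each $a \in S^n$, there are Lipschitz functions $p_a$ and $q_a$ on $M$, measurable in $a$, such that
\begin{align*}
dp_a &= (\xi_a - \bar{\delta}_a) \, dr_a + O(\theta \sqrt{E_a}), & |p_a| &\leq \theta \sqrt{E_a}, \\
dq_a &= (\xi_a^2 - \overline{\delta_\alpha^2}) \, dr_a + O(\theta E_a), & |q_a| &\leq \theta E_a.
\end{align*}
\end{lemma}

\textbf{Proof.}
We drop the subscripts and write $u = d_a \circ f$. The sawtooth function $\psi(s) = \mu(s)-s$ satisfies $|\psi| \leq \frac{\theta}{2}$. Put
\[P_1 = \int_r^t \psi(s) \, ds, \qquad P_2 = 2 \int_r^t (s-r) \, \psi(s) \, ds.\]
Then $|P_1| \leq \theta |\delta|$ and $|P_2| \leq \theta \delta^2$. Using $dt = dr+d\delta$, we compute
\begin{align*}
dP_1 &= \big ( \mu(t)-\mu(r)-\delta \big ) \, dr + \psi(t) \, d\delta, \\
dP_2 &= \Big ( 2 \int_r^t (\mu(t)-\mu(s)) \, ds - \delta^2 \Big ) \, dr + 2\delta \, \psi(t) \, d\delta.
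\end{align*}
The expressions $\mu(t)$ and $\int_r^t (\mu(t)-\mu(s)) \, ds$ do not change when $t$ varies within a $c$-cell. By Lemma \ref{functions}, we may replace $t$ by $u$ in both of them. Since $u$ and $r$ are independent of $c$, averaging gives
\[\overline{\mu(t)-\mu(r)} = u-r = \xi_a, \qquad 2 \, \overline{\int_r^t (\mu(t)-\mu(s)) \, ds} = 2 \int_r^u (u-s) \, ds = \xi_a^2.\]
Thus $p_a = \overline{P_1}$ and $q_a = \overline{P_2}$ have the required properties. This proves Lemma \ref{correctors}. \\

We fix a smooth function $\eta: \mathbb{R} \to [0,1]$ which is supported in $[\frac{\pi}{4}+\sqrt{\theta},\frac{3\pi}{4}-\sqrt{\theta}]$, equals $1$ on $[\frac{\pi}{4}+2\sqrt{\theta},\frac{3\pi}{4}-2\sqrt{\theta}]$, and satisfies $|\eta'| \leq C\theta^{-\frac{1}{2}}$. We put
\[X_a = \eta(d_a) \sin d_a \, \nabla d_a, \qquad \rho_a = \eta(r_a) \sin r_a.\]
Then $|\nabla X_a| \leq C\theta^{-\frac{1}{2}}$ and $dr_a(\hat{X}_a) = J\rho_a$. If $r_a \in \operatorname{supp} \eta$, then $\chi_\alpha = 1$ and $\gamma_\alpha = \delta_\alpha$ for all $c$. In view of (\ref{derivative.bound}), this gives
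\begin{equation}
\label{E_a}
\int_{\{a: \, r_a \in \operatorname{supp} \eta\}} E_a \, da \leq CE.
\end{equation}
At each point of $M$, the set of all $\alpha$ with $(1-\eta(r_a)) \, \gamma_\alpha \neq 0$ has measure at most $C\sqrt{\theta}$. Hence (\ref{gamma.bound}) implies
\begin{equation}
\label{edge}
\int (1-\eta(r_a)) \, |\gamma_\alpha| \, d\alpha \leq C\theta^{\frac{1}{4}} \sqrt{E}.
\end{equation}
We also note that $JG \approx G$ whenever $|G| \leq C\theta \sqrt{E}$, because $|J-1| \leq C\sqrt{E}$.

\begin{lemma}
\label{step.1}
The functions $\int \rho_a \, \bar{\delta}_a^2 \, da$ and $\zeta^2$ are negligible.
\end{lemma}

\textbf{Proof.}
Let $Y = \int p_a \, \bar{\delta}_a \, \hat{X}_a \, da$, so that $|Y| \leq C\theta E$. By (\ref{piola}), Lemma \ref{correctors}, and (\ref{E_a}),
\[\dv Y = J \int \rho_a \, (\xi_a - \bar{\delta}_a) \, \bar{\delta}_a \, da + O(\sqrt{\theta} \, E).\]
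Therefore $\int \rho_a \, \bar{\delta}_a^2 \, da \approx \int \rho_a \, \xi_a \, \bar{\delta}_a \, da$. By (\ref{taylor}), the last integral equals
\[\Big \langle \xi, \int \eta(r_a) \, \gamma_\alpha \sin r_a \, e_a \, d\alpha \Big \rangle + O(\theta E).\]
This is $O(\theta^{\frac{1}{4}} E)$, by (\ref{edge}) and the second identity in (\ref{moments}). Hence the first function is negligible. The first identity in (\ref{moments}) and (\ref{edge}) give
\[\zeta^2 \leq C \int \rho_a \, \bar{\delta}_a^2 \, da + C\sqrt{\theta} \, E.\]
This proves Lemma \ref{step.1}. \\

In the following lemma, two different slicings interact.

\begin{lemma}
\label{step.2}
The function $|\xi|^2$ is negligible.
\end{lemma}

\textbf{Proof.}
For $a,b \in S^n$, let $\kappa_{ab} = \langle \nabla d_a,\nabla d_b \rangle$. We define a smooth $(n-2)$-form on $S^n$ by
\[\Omega_{ab} = \kappa_{ab} \, \mathrm{vol}_{S^n}(X_a,X_b,\cdot,\hdots,\cdot).\]
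It is supported where $d_a,d_b \in \operatorname{supp} \eta$. It satisfies $|v^* \Omega_{ab}| \leq C \rho_a \rho_b$ and $|d\Omega_{ab}| \leq C\theta^{-\frac{1}{2}}$. Moreover,
\[dr_a \wedge dr_b \wedge v^* \Omega_{ab} = J \, \rho_a \, \rho_b \, \kappa_{ab} \, (1-\kappa_{ab}^2) \, \mathrm{vol}_g,\]
where $\kappa_{ab}$ is evaluated at $v$.

Consider the $(n-1)$-form $\Theta = \iint p_a \, dp_b \wedge v^* \Omega_{ab} \, da \, db$ on $M$. By Lemma \ref{correctors}, $|dp_b| \leq C\sqrt{E_b}$. Hence $|\Theta| \leq C\theta E$, and
\[d\Theta = \iint dp_a \wedge dp_b \wedge v^* \Omega_{ab} \, da \, db + O(\sqrt{\theta} \, E)\]
in the weak sense. We now insert $dp_a = \xi_a \, dr_a + O(|\bar{\delta}_a| + \theta \sqrt{E_a})$ and the corresponding formula for $dp_b$. The resulting error is bounded by $C \big ( E \int \rho_a \, \bar{\delta}_a^2 \, da \big )^{\frac{1}{2}} + C\theta E$, and is negligible by Lemma \ref{step.1}. Using (\ref{taylor}), we conclude that
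\[\iint \rho_a \, \rho_b \, \kappa_{ab} \, (1-\kappa_{ab}^2) \, \langle \xi,e_a \rangle \, \langle \xi,e_b \rangle \, da \, db \approx 0.\]
The left hand side is an $O(n)$-invariant quadratic form in $\xi \in T_v S^n$. Its trace is the constant $\iint \rho_a \, \rho_b \, \kappa_{ab}^2 \, (1-\kappa_{ab}^2) \, da \, db$, which is at least $C^{-1}$. This proves Lemma \ref{step.2}. \\

\begin{lemma}
\label{step.3}
For all $w \in H^1(M)$, we have
\[\int_M E \, w^2 \leq C \int_M (D \, w^2 + |\nabla w|^2).\]
\end{lemma}

\textbf{Proof.}
We first take the divergence of $\int q_a \, \hat{X}_a \, da$. Using Lemma \ref{correctors} and Lemma \ref{step.2}, we obtain
\begin{equation}
\label{interior}
\int \rho_a \, \delta_\alpha^2 \, d\alpha \approx \int \rho_a \, \xi_a^2 \, da \approx 0.
\end{equation}
It remains to replace the weight $\rho_a$ by $\chi_\alpha$. Let $L_c$ be the continuous function which vanishes outside $I_c$, has slope $1$ on $I_c \setminus [\frac{\pi}{3},\frac{2\pi}{3}]$, and is affine on $[\frac{\pi}{3},\frac{2\pi}{3}]$. Then $|L_c(t_\alpha)|+|L_c'(t_\alpha)| \leq C\chi_\alpha$ and
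\[(\sin r_a)^{1-n} \, L_c'(t_\alpha) \geq \chi_\alpha - C\rho_a.\]
At $\frac{\pi}{3}$ and $\frac{2\pi}{3}$, we may use either one-sided derivative, since $dt_\alpha$ vanishes almost everywhere on each level set of $t_\alpha$. The vector field
\[Y = \int (\sin r_a)^{1-n} \, L_c(t_\alpha) \, \delta_\alpha^2 \, \hat{e}_a \, d\alpha\]
satisfies $|Y| \leq C\theta \sqrt{E}$. Since $dt_\alpha(\hat{e}_a) = J+d\delta_\alpha(\hat{e}_a)$, formula (\ref{piola.radial}) gives
\[\int \chi_\alpha \, \delta_\alpha^2 \, d\alpha \leq \dv Y + C \int \rho_a \, \delta_\alpha^2 \, d\alpha + C \int \chi_\alpha \, |\delta_\alpha| \, |d\delta_\alpha| \, d\alpha + C\theta E.\]
We apply Young's inequality and (\ref{derivative.bound}) to the third term on the right. By (\ref{interior}) and Lemmas \ref{step.1} and \ref{step.2}, it follows that $E \leq CD+G$ for a negligible function $G$. We multiply by $w^2$ and integrate. For small $\theta$, the term $C\theta^q \int_M E \, w^2$ can be moved to the left hand side. This proves Lemma \ref{step.3}. \\

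So far, we have estimated the quadratic errors. We now turn to the linear one.

\begin{lemma}
\label{step.4}
The function $\zeta$ is negligible.
\end{lemma}

\textbf{Proof.}
Let
\[P_\alpha = \int_{r_a}^{t_\alpha} 1_{I_c}(s) \, \big ( \sin^n r_a - \sin^n \mu_c(s) \big ) \, ds,\]
and let $Y = \int (\sin r_a)^{1-n} \, P_\alpha \, \hat{e}_a \, d\alpha$. Then $|P_\alpha| \leq C\theta \, |\gamma_\alpha|$, so $|Y| \leq C\theta \sqrt{E}$. We put
\begin{align*}
\beta_\alpha &= 1_{I_c}(t_\alpha) \, \big ( \sin r_a - (\sin r_a)^{1-n} \sin^n \mu_c(t_\alpha) \big ), \\
\beta_\alpha^0 &= 1_{I_c}(r_a) \, \big ( \sin r_a - (\sin r_a)^{1-n} \sin^n \mu_c(r_a) \big ).
\end{align*}
Note that $|\beta_\alpha| \leq C\theta \chi_\alpha$. By symmetry, $\beta_* = \int \beta_\alpha^0 \, d\alpha$ is a constant, and $\beta_* = O(\theta)$. Differentiation gives
\[(\sin r_a)^{1-n} \, dP_\alpha = \beta_\alpha \, d\delta_\alpha + (\beta_\alpha - \beta_\alpha^0 + n \gamma_\alpha \cos r_a) \, dr_a.\]
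Using (\ref{piola.radial}) and (\ref{moments}), we obtain
\begin{equation}
\label{linear.identity}
\dv Y = \int \beta_\alpha \, d\delta_\alpha(\hat{e}_a) \, d\alpha + J \, \Big ( \int \beta_\alpha \, d\alpha - \beta_* \Big ) - nJ\zeta.
\end{equation}

By Lemma \ref{functions}, we may replace $t_\alpha$ by $d_a \circ f$ in the definition of $\beta_\alpha$. After averaging over $c$, Lemma \ref{symmetry} applies to each of the two terms in $\beta_\alpha$. It gives
\[\int \beta_\alpha \, d\alpha = \beta_* + O(|\xi|^2), \qquad \int \beta_\alpha \, e_a \otimes e_a \, d\alpha = \frac{\beta_*}{n} \, \id + O(|\xi|).\]
By Lemma \ref{step.2}, the second term on the right hand side of (\ref{linear.identity}) is negligible. To treat the first term, we use (\ref{adjugate}) to write
\[d\delta_\alpha(\hat{e}_a) = -\big ( 1-dt_\alpha(Q^{-1} e_a) \big ) - \langle (dv-Q) \, Q^{-1} e_a,e_a \rangle + O(\sqrt{E} \, |d\delta_\alpha|).\]
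The expression in the first bracket is nonnegative, so its contribution is $O(\theta D)$. Consequently,
\begin{align*}
\int \beta_\alpha \, d\delta_\alpha(\hat{e}_a) \, d\alpha
&= -\frac{\beta_*}{n} \, (\sigma(dv)-n) + O(\theta E + |\xi| \sqrt{E}) \\
&= \beta_* \zeta + O(\theta E + |\xi| \sqrt{E}),
\end{align*}
where the second line follows from (\ref{sigma.expansion}). The error is negligible by Lemma \ref{step.2}. Finally, $J\zeta \approx \zeta$ by Lemma \ref{step.1}. Thus (\ref{linear.identity}) reduces to $(n-\beta_*) \, \zeta \approx 0$. This proves Lemma \ref{step.4}. \\

Lemmas \ref{step.1}--\ref{step.4} together give the following estimate.

\begin{proposition}
\label{main.estimate}
There are constants $C,q>0$, depending only on $n$, such that
\[\Big | \int_M \zeta \, w^2 \Big | + \int_M (\zeta^2+|\xi|^2) \, w^2 \leq C\theta^q \int_M (D \, w^2 + |\nabla w|^2)\]
for all $w \in H^1(M)$.
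\end{proposition}

\section{Proof of Theorem \ref{main.theorem}}

We orient $M$ so that $\deg f > 0$. Suppose that the Single Scale Hypothesis holds for some $\theta$ which is sufficiently small depending on $n$. Let $v$, $\zeta$, $\xi$, and $D$ be defined as in Section \ref{approximation}. Then $\deg v = \deg f$ and $\|dv\|_\tr \leq n+1$.

Put $D' = \min \{D,\frac{1}{2}\}$, so that $D \leq CD'$. By (\ref{sigma.expansion}), there is a constant $C_1$, depending only on $n$, such that the function
\[Z = \frac{1}{2} \, D' + n\zeta - C_1 \, (|\xi|^2+\zeta^2)\]
satisfies $\sigma(dv) \leq n-Z$. Moreover, $Z \leq 1$ and $Z^2 \leq \frac{1}{4} D' + C \, (|\xi|^2+\zeta^2)$. Corollary \ref{test.function} provides a non-zero function $w \in H^1(M)$ such that
\[\int_M \Big ( \frac{4}{m-2} \, |\nabla w|^2 + \frac{1}{2} \, D' \, w^2 \Big ) \leq \int_M \big ( -2n\zeta + C \, (|\xi|^2+\zeta^2) \big ) \, w^2.\]
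Applying Proposition \ref{main.estimate} to the right hand side, we obtain
\[\int_M (|\nabla w|^2 + D \, w^2) \leq C\theta^q \int_M (|\nabla w|^2 + D \, w^2).\]
We choose $\theta_n$ so that $C\theta_n^q < 1$. Then $w$ is a non-zero constant, and $D=0$ almost everywhere. A second application of Proposition \ref{main.estimate} gives $\zeta = 0$ and $\xi = 0$. In particular, $f=v$. By (\ref{derivative.bound}), $dv$ is an orientation-preserving isometry almost everywhere.

It follows that $J=1$ and $\mathrm{adj}(dv) = (dv)^T$. We apply (\ref{piola}) with $P=1$, taking for $X$ the gradients of the coordinate functions on $S^n$. This gives $\Delta v = -nv$ in the weak sense, so $v$ is smooth. Hence $f$ is a local isometry, and therefore a Riemannian covering map. Since $M$ is connected and $S^n$ is simply connected, $f$ is an isometry. This proves Theorem \ref{main.theorem}.

\end{document}
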